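# Sinai's law for 1d SDE with a random drift and a fractional noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a one-dimensional stochastic differential equation with a symmetric random drift, driven by a fractional Brownian motion of Hurst index $H<1/2$. For every such $H$ and every strength of the disorder, we prove that the solution localizes on the scale $\log^2t$ and that its rescaled position converges to the Kesten–Golosov law. The equation has no scale function and its solution is not Markov. The proof constructs an effective potential from exit probabilities, shows that it governs all crossing times, and identifies its scaling limit as a non-degenerate Brownian motion.

## 1. Introduction

Let $b$ be a stationary random function on $\mathbb R$ and let $B$ be an independent fractional Brownian motion of Hurst index $H$. The subject of this paper is the long time behavior of
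$$dX_t=b(X_t)\,dt+dB_t,\qquad X_0=0. \tag{1}$$

When $H=1/2$ and $b$ is centered, the answer goes back to Sinai [20] for random walks and to Brox [4] and Schumacher [19] for diffusions. At time $t$, the particle sits near the bottom of a valley of depth $\log t$ of the potential $-\int b$, at a distance of order $\log^2t$ from the origin. The limit law was computed by Kesten [13] and Golosov [8]. The closest extension to our problem is due to Bolthausen and Goldsheid [2]. They treat walks on a strip, for which the potential is no longer explicit and is built from products of random matrices. In the physics literature, run-and-tumble particles were analyzed through a quasi-potential, see Ben Dor et al. [1] and Le Doussal, Majumdar and Schehr [14]. All these models are Markov, with finitely many internal states.

When $H\ne1/2$, much is known about the solvability of (1), even for distributional drifts [6, 5]. Its ergodic theory has been developed for confining drifts, by Hairer [11] and more recently by Mayorcas and Mądry [15]. The stationary laws are not Boltzmann laws [10], so there is no reason for $-\int b$ to play its usual role. Related models with a random potential have been studied numerically [9]. To our knowledge, neither a limit theorem nor the order of magnitude of $X_t$ was known for (1) with $H\neq 1/2$.

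We settle the question for all $H<1/2$: Sinai's theorem holds, with the same exponent and the same limit law. This is not what scaling suggests. Heuristically, climbing a slope $L^{-1/2}$ over a distance $L$ requires a force $L^{-1/2}$ during a time $L^{3/2}$. The Gaussian cost of such a force is $L^{2-3H}$, which would give $X_t\approx(\log t)^{1/(2-3H)}$. This guess ignores that the particle can rest in small wells while the noise relaxes, and thus pay for the obstacles one at a time.

The main difficulty is that the relevant events have probability of order $e^{-\sqrt L}$, whereas the memory of the noise decays polynomially. Moreover, an effective potential might a priori be degenerate, or be outweighed by long flights of the particle. Our substitute for the Markov property is the order-preserving character of (1). We absorb the slowest part of the noise into a tiny constant force, in the spirit of the sprinkling used for walks in dynamic environments [12]. We then show that the remaining memory can be traded for a small shift of the starting point. Waiting for the memory to fade is also an ingredient of the coupling in [11].

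Some restriction on $H$ is necessary, since the scale $\log^2t$ is wrong for $H>3/4$ (Remark 2). We do not treat the range $1/2<H\le3/4$, asymmetric environments, or white noise drifts.

The main results are stated in Section 2. Section 3 deals with the memory of the noise, and Section 4 shows that barriers grow sublinearly. The potential is constructed in Section 5, and Section 6 provides the estimate behind its non-degeneracy. The proof is completed in Section 7.

## 2. General Strategy and Main Results

### 2.1. Localization

From now on $H\in(0,1/2)$, except in Remark 2. The drift $b$ is a random $C^1$ function with law $\mathbf P$. The symbols $\mathbb P$ and $\mathbb E$ refer to the noise, $b$ being frozen. We assume the following.

- **(A1)** The law of $b$ is invariant under integer translations and under $b\mapsto-b(-\,\cdot)$. There is $r_0$ such that, for every $x$, the restrictions of $b$ to $(-\infty,x]$ and $[x+r_0,\infty)$ are independent.
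- **(A2)** The variable $\sup_{[0,1]}(|b|+|b'|)$ has a finite exponential moment.
- **(A3)** There are $b_0,C>0$ such that $\mathbf P(b\ge b_0\text{ on }[0,n])\ge e^{-Cn}$ for all $n\ge1$.
- **(A4)** There is $C$ such that, for all $n\ge1$ and $\epsilon\in\mathbb R$, the laws of $b$ and $b+\epsilon$, restricted to $[0,n]$, are at total variation distance at most $C|\epsilon|\sqrt n$.

These conditions hold for a mollified white noise of any amplitude, and for interpolations of suitable i.i.d. variables (see the Appendix). By (A2), the equation has a unique global solution for every continuous driving path. Distinct solutions driven by the same path never meet, and solutions increase with the drift.

**Theorem 1.** *There are $\sigma\in(0,\infty)$ and functions $m_t$ of the environment such that, for every $\varepsilon>0$,*
$$\mathbb P\big(|X_t-m_t|>\varepsilon\log^2t\big)\longrightarrow0\quad\text{in }\mathbf P\text{-probability, as }t\to\infty.$$
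*Moreover, $\sigma^2m_t/\log^2t$ converges in law to the distribution with density*
$$\frac2\pi\sum_{k\ge0}\frac{(-1)^k}{2k+1}\exp\Big(-\frac{(2k+1)^2\pi^2}{8}|x|\Big). \tag{2}$$
*Under $\mathbf P\otimes\mathbb P$, the variable $\sigma^2X_t/\log^2t$ has the same limit, and $\sup_{s\le t}|X_s|/\log^2t$ is tight as $t\to\infty$.*

**Remark 2.** The last assertion fails for $H>3/4$. Indeed, let $\ell=\log^2t$. If $|X|\le A\ell$ on $[0,t]$, then by (A2) all increments of $B$ of duration $\ell$ in $[0,t]$ are at most $(\log t)^{2+o(1)}$. By Sudakov's inequality and Gaussian concentration, the largest of them is at least $c\,\ell^H\sqrt{\log t}=c(\log t)^{2H+1/2}$ with probability tending to one.

### 2.2. Crossing times and the effective potential

An *upward crossing* of $[x,y]$ is a piece of solution, started at an arbitrary time $u\ge0$, that goes from $x$ to $y$. Let $T^+(x,y)$ be the first time at which such a crossing is completed. Define $T^-(x,y)$ similarly with downward crossings.

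These times only depend on the drift in $[x,y]$, and they increase with the interval. Increasing the drift decreases $T^+$ and increases $T^-$. Since solutions do not meet, we also have:

> **(O)** If a solution stays in $(x,y)$ during a time interval, then no crossing of $[x,y]$ takes place within this time interval.

For a function $W$, let
$$\mathcal R^+_W(x,y)=\max_{x\le u\le v\le y}\big(W(v)-W(u)\big),\qquad \mathcal R_W^-=\mathcal R^+_{-W}.$$
A family of events indexed by $L$ holds *with overwhelming probability* (w.o.p.) if the $\mathbf P$-probability of the complement is $O(L^{-p})$ for every $p$. Our key result is an Arrhenius law.

**Theorem 3.** *There are $\sigma,\kappa>0$ with the following property. For each $L=2^n$, one can couple $b$ with a two-sided Brownian motion $W$ of variance $\sigma^2$ so that, w.o.p., for all $-L\le x<y\le L$ and both signs,*
$$\begin{aligned}
\mathbb P\big(T^\pm(x,y)\le s\big)&\le1/L&&\text{if }\ 0\le\log s\le\mathcal R_W^\pm(x,y)-L^{1/2-\kappa},\\
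\mathbb P\big(T^\pm(x,y)>s\big)&\le1/L&&\text{if }\ \log s\ge\mathcal R_W^\pm(x,y)+L^{1/2-\kappa}.
\end{aligned}\tag{3}$$

The proof is organized around one exponent.

**Definition 4.** The *barrier exponent* $\gamma$ is the infimum of the $\gamma'>0$ such that, w.o.p., $\mathbb P\big(T^+(0,L)\le\exp(L^{\gamma'})\big)\ge1/2$.

We first prove that $\gamma<1$, which makes long flights irrelevant. The logarithm of the increments of a harmonic function can then be used as a potential. Gaussian isoperimetry shows that $\gamma>0$. Once $0<\gamma<1$, the potential is a random walk up to an error of lower order than $L^\gamma$. Comparing the scales $L$ and $L/2$ then forces $\gamma=1/2$ and $\sigma>0$.

### 2.3. Proof of Theorem 1

We take Theorem 3 for granted and use the following facts on a two-sided Brownian motion $W$ of variance $\sigma^2$, see [16, 13]. Let $p_-<0<p_+$ be the consecutive $1$-maxima surrounding $0$, and let $m$ be the $1$-minimum between them. Almost surely,
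$$W(m)<W<W(p_+)\ \text{ on }(m,p_+),\qquad W(p_+)-W(m)>1,\qquad \mathcal R^-_W(m,p_+)<1,$$
and the symmetric properties hold on $[p_-,m]$. The variable $\sigma^2m$ has density (2).

Take for $L$ the first power of two above $A\log^2t$, with $A$ large. Measure distances in units of $\log^2t$ and heights in units of $\log t$. The rescaled $W$ has a law that does not depend on $t$. By (3), the time needed to cross $[x,y]\subset[-A,A]$ is $t^{\mathcal R^\pm_W(x,y)+o(1)}$, with $\mathbb P$-probability at least $1-2/L$. (The lower bound is used only when $\mathcal R^\pm_W(x,y)>0$.)

The margin $\alpha$ and the finite grids chosen below depend only on $W$. Up to an event of arbitrarily small $\mathbf P$-probability, we may thus assume that $\alpha$ is bounded below, that the grids have bounded size, and that $|p_\pm|\le A$. By symmetry, assume $m<0$.

*First step.* For $z\in[m,0]$, we have $\mathcal R_W^+(z,p_+)>\mathcal R_W^-(z,p_+)$, because $p_+$ is the strict maximum. By continuity, there is a grid $m=z_0<\dots<z_k=0$ such that $\mathcal R_W^+(z_i,p_+)\ge\mathcal R_W^-(z_{i-1},p_+)+2\alpha$ for all $i$. With high probability, $T^-(z_{i-1},p_+)<T^+(z_i,p_+)$ for all $i$.

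Suppose that $X$ hits $p_+$ before $m$, at time $\tau$, and that its minimum on $[0,\tau]$ lies in $(z_{i-1},z_i]$. Then $T^+(z_i,p_+)\le\tau$, while $T^-(z_{i-1},p_+)\ge\tau$ by (O). This is a contradiction.

With high probability we also have $T^-(m,p_+)<t$, $T^+(m,p_+)>t$ and $T^-(p_-,m)>t$. Hence $X$ hits $m$ before time $t$ and stays in $(p_-,p_+)$ up to time $t$.

*Second step.* For $z\in[m+\varepsilon,p_+]$, we have $\mathcal R_W^+(m,z)>\mathcal R_W^-(m,z)$, because $m$ is the strict minimum. Choose a grid $(z_i)$ of this interval such that $\mathcal R_W^+(m,z_i)\ge\mathcal R_W^-(m,z_{i+1})+2\alpha$. Decreasing $\alpha$ if needed, we have $s_i:=t^{\mathcal R_W^-(m,z_{i+1})+\alpha}<t$. The increments of $B$ are stationary. So, with high probability, each window $[t-s_i,t]$ contains a downward crossing of $[m,z_{i+1}]$ and no upward crossing of $[m,z_i]$.

Suppose that $X_t>m+\varepsilon$. Let $u$ be the last visit to $m$ before $t$, and let the maximum of $X$ on $[u,t]$ lie in $[z_i,z_{i+1})$. By (O), $u\ge t-s_i$. Then $X$ itself crosses $[m,z_i]$ within the window, which is a contradiction.

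The same argument applies to the left of $m$. The theorem follows by taking for $m_t$ the median of $X_t$ under $\mathbb P$. $\square$

## 3. Truncation of the Noise

In the sequel, $L$ is a large integer and the constants $c,C>0$ do not depend on $L$.

### 3.1. Decomposition into blocks

We use a standard representation of $B$ as a superposition of pulses, compare [7]. Let $\varphi\ge0$ be a nonzero smooth function supported in $[0,1]$, and let $\Xi$ be a white noise on $\mathbb R\times(0,\infty)$. Put $I_0=(0,2)$ and $I_j=[2^j,2^{j+1})$ for $j\ge1$. For $j\ge0$ and $k\in\mathbb Z$, set
$$G_{j,k}(t)=\int_{[k2^j,(k+1)2^j)\times I_j}\lambda^{H-1}\varphi\Big(\frac{t-u}\lambda\Big)\,\Xi(du,d\lambda)=:2^{jH}g_{j,k}(2^{-j}t-k).$$
The increment of $\sum_{j,k}(G_{j,k}(t)-G_{j,k}(0))$ over a duration $s$ has variance
$$\iint\lambda^{2H-2}\Big[\varphi\Big(\frac{s+u}\lambda\Big)-\varphi\Big(\frac u\lambda\Big)\Big]^2du\,d\lambda=cs^{2H}.$$
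After normalizing $\varphi$, we may take this sum as $B$.

The *blocks* $g_{j,k}$ are independent centered Gaussian functions vanishing outside $(0,3)$. Those of level $j=0$ are continuous and identically distributed, and we give them the supremum norm. Those of level $j\ge1$ are smooth and identically distributed, and we give them the $C^1$ norm. By Fernique's theorem, $\mathbb E\exp(2c_0\|g_{j,k}\|^2)\le2$ for some $c_0>0$.

We say that the block $(j,k)$ *starts* at time $k2^j$ and has *support* $[k2^j,(k+3)2^j]$. Each time belongs to at most four supports per level. Let $\mathcal F_t$ be generated by the blocks starting at or before $t$.

### 3.2. Scales and good environments

Since $H<1/2$, we can fix $\chi\in(1/2,1-H)$. Then $\theta:=1/(2\chi)$ satisfies $1/2<\theta<1$ and $\theta(2-2H)>1$. Fix $\nu\in(1,\theta(2-2H))$ and put
$$\ell_0=\lceil(\log L)^\theta\rceil,\quad d=\big\lceil\exp\big((\log L)^{(1+\theta)/2}\big)\big\rceil,\quad J=\lceil(\log L)^\nu\rceil,\quad\epsilon_0=2^{-J/4}.$$
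Thus $d=L^{o(1)}$, $d$ exceeds every power of $\log L$, and $\epsilon_0$ is smaller than every negative power of $L$. By (A4), we have the following principle.

> **(T)** An event depending on the drift in $[-4L,4L]$ holds w.o.p. for $b$ if and only if it holds w.o.p. for $b+\epsilon_0$, and likewise for $b-\epsilon_0$.

Call $b$ *good* if $|b|+|b'|\le\log^2L$ on $[-4L,4L]$, and if each subinterval of $[-4L,4L]$ of length $d$ contains an interval of length $\ell_0$ on which $b\ge b_0$ and another one on which $b\le-b_0$. Such a subinterval offers at least $cd/\ell_0$ independent trials, each succeeding with probability at least $e^{-C\ell_0}$. By (A1)–(A3), $b$ is therefore good w.o.p.

We use two further parameters, to be chosen later: a positive power $M$ of $L$, and an integer $R$ with
$$d^2M^{2\theta}\le R\le L/100.$$
We write $\eta=\exp(-R/d^2)$. Let $\hat g=g\min(1,M/\|g\|)$, and define the *truncated noise*
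$$Z(t)=\sum_{j\le J}\sum_k2^{jH}\hat g_{j,k}(2^{-j}t-k).$$
Its law is symmetric and invariant under time shifts by $2^J$. From now on, solutions are driven by $Z$ unless stated otherwise. Their crossing times are denoted by $\hat T^\pm$, with a subscript when the drift is not $b$.

**Lemma 5.** *If $\log t\le c_0M^2$, then for all $x<y$,*
$$\mathbb P\big(\hat T^+_{b-\epsilon_0}(x,y)\le t\big)-L^{-2}\le\mathbb P\big(T^+(x,y)\le t\big)\le\mathbb P\big(\hat T^+_{b+\epsilon_0}(x,y)\le t\big)+L^{-2}.$$
*The same holds for $T^-$, with $\epsilon_0$ replaced by $-\epsilon_0$.*

*Proof.* Outside an event of probability at most $C(t+J)e^{-2c_0M^2}\le L^{-2}$, all blocks whose support meets $[0,t]$ satisfy $\|g_{j,k}\|\le M2^{(j-J)_+/4}$. Then $B-Z$ is $C^1$ on $[0,t]$, with derivative bounded by
$$4M\sum_{j>J}2^{-j(1-H)+(j-J)/4}\le\epsilon_0.$$
The claim follows by comparison. $\square$

### 3.3. Traps and forced crossings

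Let $\mu_j=c_1\ell_0^{1-H}\max\big(1,(2^j/\ell_0)^\chi\big)$, with $c_1$ small. Call a block *large* if $\|\hat g_{j,k}\|>\mu_j$. Our choices give
$$\mu_j^2\ge2^j,\qquad \mu_0^2/J\to\infty. \tag{4}$$
Let $Z^\circ$ be the contribution to $Z$ of the blocks that are not large. Write $Z^\circ=Z_1+Z_2$, where $Z_1$ collects the levels with $2^j\le\ell_0$. Summing geometric series and using $\chi<1-H$, we get
$$|Z_1|\le\ell_0/3,\qquad|Z_2'|\le b_0/2,$$
provided $c_1$ is small enough.

Let $h$ be $C^1$ with $h'\ge-b_0/2$, and consider a solution driven by $Z^\circ+h$. While it lies in a region where $b\ge b_0$, its increments are at least $-2\ell_0/3$. It therefore cannot cross such a region of length $\ell_0$ downwards. This gives the following statement and its mirror image.

> **(P)** If $b$ is good and $h'\ge-b_0/2$, a solution driven by $Z^\circ+h$ never decreases by $d$ inside $[-4L,4L]$.

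**Lemma 6.** *Let $b$ be good and $0\le v-u\le5\cdot2^J$. Give arbitrary values to the blocks whose support contains $u$ or $v$, and integrate over the others. With probability at least $1-\eta$, every solution starting in $[-3L,3L]$ at time $u$ stays at distance less than $R$ from its starting point during $[u,v]$. If $v-u\le1$, this holds surely.*

*Proof.* The last claim follows from $\log^2L+CM<R$.

Let $\mathcal L$ be the set of large blocks whose support meets $[u,v]$. The union of these supports cuts $[u,v]$ into at most $2|\mathcal L|+1$ intervals. On an uncovered interval, the solution moves by less than $d$, by (P). On a covered interval, we simply bound the drift and the oscillation of the noise. As long as the solution remains in $[-4L,4L]$, its displacement is thus at most
$$Cd\Big(1+\sum_{(j,k)\in\mathcal L}w_{j,k}\Big),\qquad w_{j,k}:=2^j+2^{jH}\|\hat g_{j,k}\|. \tag{5}$$

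There are at most eight prescribed blocks per level. Such a block can be large only if $\mu_j\le M$, which implies $2^j\le\ell_0M^{2\theta}$. Since $2\theta H+1\le2\theta$, the prescribed blocks contribute at most $C\ell_0M^{2\theta}$ to the sum. The corresponding part of (5) is less than $R/2$.

For the other large blocks, $w_{j,k}\le2\|g_{j,k}\|^2$ by (4). At most $C2^J$ blocks meet $[u,v]$. Hence the sum $S$ of $\|g_{j,k}\|^2$ over the large non-prescribed blocks satisfies
$$\mathbb Ee^{c_0S}\le\big(1+2e^{-c_0\mu_0^2}\big)^{C2^J}\le2.$$
So (5) is less than $R$, except with probability at most $2e^{-cR/d}\le\eta$. $\square$

**Lemma 7.** *If $b$ is good, $[x,y]\subset[-3L,3L]$ and $y-x\ge1$, then*
$$\mathbb P\big(\hat T^\pm(x,y)\le\exp(d^4(y-x))\big)\ge1/2.$$
*Moreover, every solution leaves $(x,y)$ almost surely.*

*Proof.* Add a constant $h_k$ to the white noise on $[k,k+1)\times[1,2)$, for $k\ge0$. This adds to the level-zero part of the noise a function $h$ with
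$$h'(t)=\sum_k(h_k-h_{k-1})\bar\varphi(t-k),\qquad\bar\varphi(t)=\int_1^2\lambda^{H-1}\varphi(t/\lambda)\,d\lambda,$$
where $h_{-1}=0$. Choose a sawtooth sequence. In each period, $h_k$ jumps from $0$ to $3d/\int\bar\varphi$, and then returns to $0$ by steps small enough to ensure $h'\ge-b_0/2$. A period lasts at most $Cd$.

A solution driven by $Z^\circ+h$ gains at least $2d$ in the two units of time following a jump. By (P), it loses less than $d$ in the rest of the period. It thus goes from $x$ to $y$ within $\lceil(y-x)/d\rceil$ periods, after which we set $h_k=0$. This takes a time at most $CL$, and $\sum h_k^2\le Cd^3(y-x)$.

The event that all blocks meeting $[0,CL]$ have norm at most $\mu_0$ is symmetric and has probability at least $1/2$. By the Cameron–Martin formula and Jensen's inequality, its translate by the above shift has probability at least $\frac12e^{-Cd^3(y-x)}$. On this translate all the norms are at most $\mu_0+Cd\le M$, so the truncation is inactive and a crossing occurs.

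Attempts that start at multiples of $2^J$ and are separated by gaps longer than $3\cdot2^J$ are independent and identically distributed. Since $J+\log L=o(d)$, the bound follows. The last claim follows from (O). $\square$

### 3.4. Forgetting the past

Let $\psi_{x,y}(z)$ be the probability that the solution started from $z$ at time $0$ hits $y$ before $x$. We set $\psi_{x,y}=0$ on $(-\infty,x]$ and $\psi_{x,y}=1$ on $[y,\infty)$. This function is nondecreasing.

**Lemma 8.** *Let $b$ be good and $[x,y]\subset[-3L,3L]$. Consider a solution that is at $z\in[x,y]$ at a finite stopping time $\tau$. Let $p$ be the conditional probability, given $\mathcal F_\tau$, that it subsequently hits $y$ before $x$. Whatever the values of the blocks generating $\mathcal F_\tau$,*
$$p\ge(1-\eta)\,\psi_{x,y}(z-R),\qquad1-p\ge(1-\eta)\big(1-\psi_{x,y}(z+R)\big). \tag{6}$$
*In particular,*
$$\psi_{x,y}(z-R)-\eta\le p\le\psi_{x,y}(z+R)+\eta. \tag{7}$$
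*The same holds if $\psi_{x,y}$ is defined with any other integer starting time.*

*Proof.* The blocks starting after $\tau$ are independent of $\mathcal F_\tau$ and keep their original law, since $\{\lfloor\tau\rfloor=n\}\in\mathcal F_n$. Choose an $\mathcal F_\tau$-measurable integer $v\in(\tau+3\cdot2^J,\tau+5\cdot2^J]$ that is congruent, modulo $2^J$, to the starting time in the definition of $\psi_{x,y}$.

We may assume $z-R>x$. Let $A$ be the event that the solution started from $z-R$ at time $v$ hits $y$ before $x$. It depends only on the blocks whose support meets $[v,\infty)$, and all of these start after $\tau$. Its conditional probability is thus $\psi_{x,y}(z-R)$.

Condition further on these blocks. By Lemma 6, our solution stays above $z-R$ during $[\tau,v]$ with probability at least $1-\eta$. If this happens and $A$ occurs, it hits $y$ before $x$. The second inequality in (6) is symmetric. $\square$

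For $y-x\ge3R$, define the *escape probabilities*
$$q^+(x,y)=\psi_{x,y}(x+2R),\qquad q^-(x,y)=\mathbb P(\text{the solution started from }y-2R\text{ at time }0\text{ hits }x\text{ before }y).$$
They depend only on the drift in $[x,y]$. The first one increases with the drift and the second one decreases. By (6), a solution that is at $x+3R$ at a stopping time hits $y$ before $x$ with conditional probability at least $q^+(x,y)/2$.

**Lemma 9.** *Let $b$ be good, $[x-3R,y]\subset[-3L,3L]$ and $y-x\ge3R$. The following bounds and their mirror images hold.*

*(i) For $t\ge1$, $\ \mathbb P(\hat T^+(x,y)\le t)\le4t\,q^+(x,y)$. Here $[x,y]\subset[-3L,3L]$ suffices.*

*(ii) Assume that $y-x\in3R\mathbb N$, and let $\mathcal Z=\{x,x+3R,\dots,y-3R\}$. If $\mathbb P(\hat T^+(z-3R,z+3R)\le t_0)\ge1/4$ for all $z\in\mathcal Z$, then*
$$\mathbb E\,\hat T^+(x,y)\le CL\,(t_0+2^J)\max_{z\in\mathcal Z}\frac1{q^+(z-3R,y)}.$$

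*Proof.* (i) Consider a crossing that stays in $[x,y]$, starts at time $u$ and ends before $t$. At time $n=\lceil u\rceil\le t$, it is below $x+R$, by Lemma 6. The solution started from $x+R$ at time $n$ therefore hits $y$ before $x$. By Lemma 8 applied at time $0$, this event has probability at most $2q^+(x,y)$. Sum over $n$.

(ii) Start a solution from $x$, and restart it from $x$ whenever it hits $x-3R$. When it reaches $y$, a crossing of $[x,y]$ has occurred. Cut the trajectory into steps, each going from a point $z\in\mathcal Z$ to $z\pm3R$.

By (O), a step is over as soon as a crossing of $[z-3R,z+3R]$ has taken place since it began. Using independent windows as in Lemma 7, we see that its conditional mean duration is at most $C(t_0+2^J)$.

From $z$, the conditional probability of reaching $y$ before $z-3R$ is at least $q^+(z-3R,y)/2$. So the mean number of downward steps from $z$ is at most $2/q^+(z-3R,y)$. The number of upward steps from $z$ exceeds the number of downward steps from $z+3R$ by at most one. Summing over $z$ gives the result. $\square$

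## 4. Sublinear Growth of the Barriers

Lemma 7 gives barriers of size $L^{1+o(1)}$. We now gain a power of $L$. The point is that, by symmetry, half of an interval can be crossed almost for free with probability $1/2$.

**Proposition 10.** *We have $\gamma<1$.*

*Proof.* Fix $\delta>0$ with $\theta(1+2\delta)<1$. Take $M=L^{1/2+\delta}$ and $R=\lceil d^2M^{2\theta}\rceil$, so that $R\le L^{1-c}$.

*First step.* For integers $x\le y$, let $\Lambda(x,y)=-\log\big(\frac12q^+(x,y+3R)\big)$. This is nondecreasing in $y$. For good $b$ and $x\le y\le z$ in $[-2L,2L]$,
$$\Lambda(x,z)\le\Lambda(x,y)+\Lambda(y,z),\qquad\Lambda(x,y)\le Cd^4(y-x+R). \tag{8}$$
The first bound is (6), applied at the hitting time of $y+3R$. The second one follows from Lemmas 7 and 9(i).

*Second step.* Let $K_0$ be a large even integer, $L_j=3RK_0^j$, and $\lambda_j=\|\Lambda(0,L_j)\wedge L^2\|_{L^2(\mathbf P)}$. Fix $j$ with $L_{j+1}\le L$, and write $y=L_{j+1}+3R$ and $\psi=\psi_{0,y}$.

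Let $A$ be the event that the solution started from $y/2$ is at least as likely to leave $(0,y)$ through $y$ as through $0$. By reflection, $\mathbf P(A)\ge1/2$. Suppose that $b$ is good and belongs to $A$, so that $\psi(y/2)\ge1/2$. We claim that
$$q^+(z,y)\ge\frac1{8L}\quad\text{for some integer }z\in[0,y/2]. \tag{9}$$
If $\psi(2R)\ge1/4$, take $z=0$. Otherwise, some multiple $z\le y/2$ of $R$ satisfies $\psi(z+2R)-\psi(z+R)\ge1/(4L)$. Applying (7) at the hitting time of $z$ gives
$$\psi(z+2R)\le q^+(z,y)+\psi(z+R)+\eta,$$
and (9) follows.

Put $\Lambda_i=\Lambda(iL_j,(i+1)L_j)\wedge L^2$ for $0\le i<K_0$. Since $y/2\le(K_0/2+1)L_j$, we deduce from (8) and (9) that, for good $b$,
$$\Lambda(0,L_{j+1})\le\sum_{i\le K_0/2}\Lambda_i+\mathbf 1_{A^c}\sum_{i>K_0/2}\Lambda_i+\log(16L).$$
The $\Lambda_i$ are identically distributed, and they form three independent families according to $i$ modulo $3$. So each of the two sums is within $C\sqrt{K_0}\,\lambda_j$ of its mean in $L^2(\mathbf P)$. Environments that are not good contribute $o(1)$. Therefore
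$$\lambda_{j+1}\le\Big[\sqrt{\tfrac12(K_0/2+1)^2+\tfrac12K_0^2}+C\sqrt{K_0}\Big]\lambda_j+C\log L\le0.9K_0\lambda_j+C\log L,$$
if $K_0$ is a large enough constant, because $\sqrt{5/8}<0.8$. By (8), $\lambda_0\le Cd^4R$. Hence $\lambda_j\le Cd^4(0.9)^jL_j$.

*Third step.* Let $\ell$ be the largest $L_j$ below $\sqrt{RL}$. Then $j\ge c\log L$, so $\lambda_j\le\ell L^{-c}$. Let $y$ be the first multiple of $\ell$ above $L$. Apply Hoeffding's inequality to the variables $\Lambda(i\ell,(i+1)\ell)$, truncated at the level $Cd^4\ell$ given by (8). W.o.p., their sum over $0\le i<y/\ell$ is at most
$$2L^{1-c}+d^5\sqrt{\ell L}\le L^{1-c'}.$$
By (8), $q^+(z,y)\ge\exp(-2L^{1-c'})$ for all integers $z\in[-3R,y-3R]$, after decreasing $c'$ if needed. Lemma 9(ii), with $t_0=\exp(6d^4R)$, shows that $\mathbb E\,\hat T^+(0,y)\le\exp(L^{1-c''})$ w.o.p.

By (T), the same holds for the drift $b-\epsilon_0$. Markov's inequality and Lemma 5 complete the proof. $\square$

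## 5. Construction of the Potential

Fix a small $\delta>0$ with $\gamma+3\delta<1$. From now on,
$$M=L^{\gamma/2+\delta},\qquad R=\lceil L^{\gamma+3\delta}\rceil,\qquad N=L^{\gamma+\delta},\qquad E=R^{\gamma+\delta}.$$
These values are admissible, and $\eta\le e^{-2N}$. Here $N$ bounds the barriers in the whole box, and $E$ bounds them at the scale $R$.

Call $b$ *very good* if it is good and if, for all integers $x<y$ in $[-3L,3L]$ with $y-x\ge3R$,
$$\mathbb P\big(\hat T^\pm(x,y)\le\exp((y-x)^{\gamma+\delta/2})\big)\ge1/4. \tag{10}$$

**Lemma 11.** *The drift is very good w.o.p. If it is very good, then for $x,y$ as above,*
$$-\log q^\pm(x,y)\le(y-x)^{\gamma+\delta/2}+\log16. \tag{11}$$
*In particular, $q^\pm(x,y)\ge e^{-N}$ and $q^\pm(x,x+6R)\ge e^{-E}$.*

*Proof.* By Definition 4, (A1) and a union bound, (10) holds w.o.p. with $T^\pm$ and $1/2$ in place of $\hat T^\pm$ and $1/4$. By Lemma 5, it holds for $\hat T^+_{b+\epsilon_0}$ and $\hat T^-_{b-\epsilon_0}$. By (T), it holds for $b$. The bound (11) is Lemma 9(i). $\square$

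Let $a$ be the first multiple of $3R$ above $2L$, let $\psi=\psi_{-a,a}$, and let $\mathbb G=3R\mathbb Z\cap(-a,a)$. The *potential* is
$$V(x)=\log D(x),\qquad D(x)=\psi(x+2R)-\psi(x-2R),\qquad x\in\mathbb G.$$
For a Markov diffusion, this would be the logarithm of an increment of the scale function. Maxima of $V$ and the quantities $\mathcal R^\pm_V$ are taken over points of $\mathbb G$.

**Proposition 12.** *Let $b$ be very good.*

*(i) We have $e^{-N}/3\le D\le1$ on $\mathbb G$. The values of $V$ at neighboring points differ by at most $CE$.*

*(ii) For $x,y\in\mathbb G$ with $y-x\ge6R$,*
$$-\log q^+(x,y)=\max_{[x,y]}V-V(x)+O(E),\qquad-\log q^-(x,y)=\max_{[x,y]}V-V(y)+O(E).$$

*(iii) For $x<y$ in $\mathbb G\cap[-3L/2,3L/2]$ and $t\ge1$,*
$$\mathbb P\big(\hat T^\pm(x,y)\le t\big)\le t\,e^{-\mathcal R^\pm_V(x,y)+CE},\qquad\mathbb E\,\hat T^\pm(x,y)\le e^{\mathcal R^\pm_V(x,y)+CE}.$$

*Proof. First step.* Let $x\in\mathbb G$. Start a solution from $x+2R$ and apply (7) when it leaves $(x,a)$. This gives
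$$D(x)+\eta\ge q^+(x,a)\big(1-\psi(x-R)\big).$$
Symmetrically, $D(x)+\eta\ge q^-(-a,x)\,\psi(x+R)$. One of the numbers $1-\psi(x-R)$ and $\psi(x+R)$ is at least $1/2$. By Lemma 11, $D(x)\ge e^{-N}/2-\eta\ge e^{-N}/3$. In particular, $\eta\le D/2$ on $\mathbb G$.

*Second step.* Let $x+6R\le y\le a$, with $y\in3R\mathbb Z$. Applying (7) at the exit time from $(x,y)$, we get
$$\psi(x+2R)\ge q^+(x,y)\,\psi(y-R)+\big(1-q^+(x,y)\big)\psi(x-R)-\eta.$$
Therefore
$$q^+(x,y)\big[\psi(y-R)-\psi(x-R)\big]\le2D(x). \tag{12}$$
For $y=x+6R$, the bracket is at least $D(x+3R)$. So $D(x+3R)\le2e^ED(x)$. Together with the symmetric bound, this proves (i).

Now start from $x+5R$ and use the upper bound in (7). We obtain
$$\psi_{x,y}(x+5R)\big[\psi(y+R)-\psi(x+R)\big]\ge D(x+3R)-\eta.$$
By (6) applied at the hitting time of $x+6R$, we have $q^+(x,y)\ge\frac12e^{-E}\psi_{x,y}(x+5R)$. Hence
$$q^+(x,y)\big[\psi(y+R)-\psi(x+R)\big]\ge e^{-CE}D(x). \tag{13}$$

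Let $y\in\mathbb G$. The bracket in (13) is at most $\sum_{z\in\mathbb G\cap[x,y]}D(z)\le L\max_{[x,y]}D$. The bracket in (12) is at least $\max_{[x+3R,y-3R]}D$, hence at least $e^{-CE}\max_{[x,y]}D$ by (i). Since $\log L\le E$, this proves (ii) for $q^+$. The case of $q^-$ is symmetric.

*Third step.* Choose $z\in\mathbb G\cap[x,y]$ such that $\mathcal R^+_V(x,y)=\max_{[z,y]}V-V(z)$. If $y-z\ge6R$, the first bound in (iii) follows from $\hat T^+(x,y)\ge\hat T^+(z,y)$, Lemma 9(i) and (ii). Otherwise it is trivial by (i). The second bound follows from (i), (ii) and Lemma 9(ii) with $t_0=e^E$, since $J\le E$. $\square$

## 6. Response to a Small Force

So far, nothing prevents the potential from being almost flat. We exclude this by showing that a small constant force tilts it by a definite amount.

**Proposition 13.** *We have $\gamma>0$.*

*Proof.* Assume that $\gamma=0$, and take $\delta=1/100$ in Section 5. Put
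$$\epsilon_1=L^{-2/3},\qquad r=\epsilon_1/\log^3L.$$
By (A4) and Lemma 11, both $b$ and $b+\epsilon_1$ are very good with probability tending to one. Fix such a $b$.

*First step.* Let $\mathbf g_k$ be the family of blocks of level at most $J$ that start at the integer time $k$. Equip it with the maximum of the norms, and let $\mu$ be its law. The Gaussian isoperimetric inequality [3, 21] states that
$$\mathcal N^{-1}\big(\mu(A+\mathcal K_s)\big)\ge\mathcal N^{-1}\big(\mu(A)\big)+s$$
for Borel sets $A$, where $\mathcal N$ is the standard normal distribution function and $\mathcal K_s$ is the Cameron–Martin ball of radius $s$. Elements of $\mathcal K_s$ have norm at most $Cs$, with $C$ independent of $L$. So enlarging $A$ by $r$ in norm increases its measure by at least $cr\min(\mu(A),1-\mu(A))$. Applying this to the level sets of a bounded Borel function $\Phi$ gives
$$\int\sup_{\|h\|\le r}\Phi(\mathbf g+h)\,\mu(d\mathbf g)\ge\int\Phi\,d\mu+c_2r\int|\Phi-\operatorname{med}\Phi|\,d\mu. \tag{14}$$
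Such suprema are universally measurable, which is enough for what follows.

*Second step.* Let $n=a/(3R)$ and $\psi_i=\psi(-a+6Ri)$ for $0\le i\le n$. By Proposition 12(i),
$$\psi_{i+1}-\psi_i\ge e^{-N}/3>\eta.$$
Let $\lambda=c_2r/12$. Define $F$ on $[0,1]$ by $F(0)=0$ and $F'=e^{-\lambda i}$ on $(\psi_i,\psi_{i+1})$.

Let $Y$ be the solution with drift $b$ started from $a-3R$ at time $0$. For $k\ge-1$, let $f_k$ be the probability that $Y$ leaves $(-a,a)$ through $a$, as a function of the blocks starting at or before time $k$. Thus $f_{k-1}=\int f_k\,\mu(d\mathbf g_k)$.

Let $k\ge0$, and fix arbitrary values for the blocks starting before $k$. They determine $Y$ on $[0,k]$. We claim that
$$\int\sup_{\|h\|\le r}F\big(f_k(\mathbf g_k+h)\big)\,\mu(d\mathbf g_k)\ge F(f_{k-1}). \tag{15}$$
This is trivial if $Y$ has already left $(-a,a)$. Otherwise, by (7), all the values of $f_k$ lie in $[\psi(Y_k-R)-\eta,\psi(Y_k+R)+\eta]$. They are therefore contained in at most four consecutive intervals $[\psi_i,\psi_{i+1}]$. On these intervals, $se^{-3\lambda}\le F'\le s$ for some $s>0$.

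Write $\omega=\int|f_k-f_{k-1}|\,d\mu$. Then
$$\int F(f_k)\,d\mu\ge F(f_{k-1})-3\lambda s\,\omega,\qquad\int\big|F(f_k)-\operatorname{med}F(f_k)\big|\,d\mu\ge\tfrac12se^{-3\lambda}\omega\ge\tfrac14s\,\omega.$$
Together with (14), this proves (15).

Let $U_k$ be the supremum of $F(f_k)$ over all perturbations of norm at most $r$ of each of $\mathbf g_0,\dots,\mathbf g_k$, and let $U_{-1}=F(f_{-1})$. Applying (15) to each perturbed past shows that $(U_k)$ is a submartingale. By (7), $f_{-1}\ge\psi(a-4R)-\eta\ge\psi_{n-2}$. Hence, for all $k$,
$$\mathbb E\big[F(1)-U_k\big]\le F(1)-F(\psi_{n-2})\le e^{-\lambda(n-2)}. \tag{16}$$

*Third step.* The map $g\mapsto\hat g$ is $2$-Lipschitz. Any of the above perturbations thus changes $Z$ by $\Delta_0+\Delta_1$, where $\Delta_0$ comes from level zero, $|\Delta_0|\le8r$ and $|\Delta_1'|\le Cr$.

Let $Y'$ be the perturbed solution. Then $\tilde Y=Y'-\Delta_0$ is driven by $Z$. As long as $Y'\in[-a,a]$, its drift is
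$$b(\tilde Y+\Delta_0)+\Delta_1'\le b(\tilde Y)+Cr\log^2L\le b(\tilde Y)+\epsilon_1.$$
Let $Y^*$ be the solution with drift $b+\epsilon_1$ and unperturbed noise, started from $a-1-2R$. By comparison, $Y'\le Y^*+8r$ until $Y'$ leaves $(-a,a)$.

Consequently, if $Y^*$ hits $-a-1$ before $a-1$ and does so by time $k$, then every perturbed solution has left through $-a$ by that time. In this case $U_k=0$. Let $k\to\infty$ in (16), and use $F(1)\ge\psi_1\ge e^{-N}/3$. We get
$$q^-_{b+\epsilon_1}(-a-1,a-1)\le3e^{N-\lambda(n-2)}.$$
The left-hand side is at least $e^{-N}$, because $b+\epsilon_1$ is very good. But $\lambda n\ge L^{1/3-4\delta}$ and $N=L^\delta$. This is a contradiction. $\square$

## 7. Scaling Limit of the Potential

We now know that $0<\gamma<1$.

### 7.1. Gaussian approximation

We use Sakhanenko's theorem [18] in the following form. Let $\xi_1,\dots,\xi_n$ be independent centered variables with $|\xi_i|\le K$. They can be coupled with independent centered Gaussian variables $\zeta_i$ of the same variances so that, for a universal $c>0$,
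$$\mathbf E\exp\Big(\frac cK\max_{k\le n}\Big|\sum_{i\le k}(\xi_i-\zeta_i)\Big|\Big)\le1+\sqrt n. \tag{17}$$

**Proposition 14.** *There is $\kappa\in(0,\gamma)$ with the following property. For every large $L$, there are $v_L\in[0,L]$ and a coupling of $b$ with a standard two-sided Brownian motion $\beta$ such that, w.o.p., (3) holds for all $-L\le x<y\le L$, with $W=v_L\beta$ and with $L^{\gamma-\kappa}$ in place of $L^{1/2-\kappa}$.*

*Proof.* Put $\vartheta=\gamma(1-\gamma)/2$ and $\kappa=\gamma\vartheta/2$. Let $\ell$ be the first multiple of $3R$ above $L^{1-\vartheta}$, and let $K=\ell^{\gamma+\delta}$. Since $\vartheta+\gamma^2=\gamma-\vartheta$, we can choose $\delta$ so small that $R=o(\ell)$ and
$$L^\vartheta E+K\log^2L\le L^{\gamma-3\kappa/2}. \tag{18}$$

*First step.* For the $i$ such that $[i\ell,(i+1)\ell]\subset[-3L/2,3L/2]$, let $q_i^\pm=q^\pm(i\ell,(i+1)\ell-3R)$ and
$$\xi_i(b)=\min(-\log q_i^+,K)-\min(-\log q_i^-,K).$$
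By (A1), these variables are independent, identically distributed and symmetric. They are bounded by $K$ and nonincreasing in $b$.

If $b$ is very good, the truncation at $K$ is inactive, by (11). Proposition 12 then gives
$$\xi_i=V((i+1)\ell)-V(i\ell)+O(E).$$
It also shows, together with (11), that $V$ oscillates by at most $K+CE$ on each $[i\ell,(i+1)\ell]$. There are $O(L^\vartheta)$ indices. Hence $V-V(0)$ is within $O(L^\vartheta E+K)$ of the two-sided random walk with steps $\xi_i$.

*Second step.* By (T), the same holds w.o.p. for the potentials $V_{b\pm\epsilon_0}$, with steps $\xi_i(b\pm\epsilon_0)$. By monotonicity,
$$\xi_i(b+\epsilon_0)\le\xi_i(b)\le\xi_i(b-\epsilon_0).$$
By (A4), the expectations of these three variables differ by at most $CK\epsilon_0\sqrt L$. Markov's inequality gives $\sum_i|\xi_i(b\pm\epsilon_0)-\xi_i(b)|\le1$ w.o.p.

*Third step.* Define $v_L$ by $v_L^2\ell=\operatorname{Var}\xi_0$. Use (17) on each half-line and interpolate by Brownian bridges. This produces $W=v_L\beta$, whose oscillation on each interval of length $\ell$ in $[-2L,2L]$ is at most $K\log L$ w.o.p. By (18), w.o.p.,
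$$\max_{\mathbb G\cap[-5L/4,5L/4]}\big|V_{b\pm\epsilon_0}-V_{b\pm\epsilon_0}(0)-W\big|\le CL^{\gamma-3\kappa/2}.$$
In particular, $\mathcal R^\pm_W(-L,L)\le2N$ by Proposition 12(i). Since $N=o(M^2)$, all the times involved in (3) are covered by Lemma 5; for the second line, it suffices to consider the smallest admissible $s$.

Apply Proposition 12(iii) to $b\pm\epsilon_0$, and then Markov's inequality and Lemma 5. This proves (3) for $x,y\in\mathbb G$, with an error $CL^{\gamma-3\kappa/2}$. For general $x<y$, shrink or enlarge the interval to grid points. This changes $\mathcal R_W^\pm$ by $O(K\log L)$. $\square$

### 7.2. Proof of Theorem 3

Let $\Gamma(\ell)$ be the logarithm of the smallest $s\ge1$ such that $\mathbb P(T^+(0,\ell)\le s)\ge1/2$. Put $\mathcal G(\ell)=\mathbf E[\Gamma(\ell)\wedge\ell]$. These quantities are defined from equation (1) and involve no truncation.

Let $L$ be a power of two and $c_*=\mathbf E\,\mathcal R^+_\beta(0,1)>0$. By Proposition 14, w.o.p.,
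$$\big|\Gamma(\ell)-v_L\mathcal R^+_\beta(0,\ell)\big|\le L^{\gamma-\kappa}\qquad\text{for }\ell\in\{L/2,L\}. \tag{19}$$
Also $\Gamma(\ell)\le\ell$ w.o.p., since $\gamma<1$. Taking expectations, we get
$$\mathcal G(\ell)=c_*v_L\sqrt\ell+O(L^{\gamma-\kappa}).$$
This computes $\mathcal G(L/2)$ in two ways, from the scale $L$ and from the scale $L/2$. Therefore
$$v_L-v_{L/2}=O(L^{\gamma-\kappa-1/2}). \tag{20}$$

If $\gamma>1/2$, decrease $\kappa$ so that $\gamma-\kappa>1/2$. Summing (20) gives $v_L=O(L^{\gamma-\kappa-1/2})$.

If $\gamma\le1/2$, summing (20) gives $v_L=\sigma+O(L^{\gamma-\kappa-1/2})$ for some $\sigma\ge0$. When $\gamma<1/2$, we must have $\sigma=0$, because $\mathcal G(L)\le L^{\gamma+o(1)}$ by Definition 4.

Hence, unless $\gamma=1/2$ and $\sigma>0$, we have $v_L\sqrt L=O(L^{\gamma-\kappa})$. By (19), $\Gamma(L)\le L^{\gamma-\kappa}\log^2L$ w.o.p. along the powers of two. Since $\Gamma$ is nondecreasing, $\Gamma(L)\le L^{\gamma-\kappa/2}$ w.o.p. along all integers. This contradicts the definition of $\gamma$.

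We conclude that $\gamma=1/2$ and that $v_L=\sigma+O(L^{-\kappa})$ with $\sigma>0$. Replacing $v_L\beta$ by $\sigma\beta$ in Proposition 14 costs $O(L^{1/2-\kappa}\log L)$ w.o.p. Theorem 3 follows, with $\kappa/2$ in place of $\kappa$. $\square$

## Appendix

We check (A1)–(A4) in two cases. Let $\varrho\ge0$ be a nonzero, even, smooth function with compact support.

*Mollified white noise.* Let $b(x)=\int\varrho(x-y)\,dw(y)$, where $w$ is a two-sided Brownian motion. Then (A1) is clear, and (A2) is Fernique's theorem.

Adding $\epsilon$ to $b$ on $[0,n]$ amounts to a Cameron–Martin shift of $w$ of norm at most $C|\epsilon|\sqrt n$. This gives (A4), and also $p:=\mathbf P(b\ge1\text{ on }[0,1])>0$. Gaussian variables with nonnegative covariances are associated [17]. Hence $\mathbf P(b\ge1\text{ on }[0,n])\ge p^n$, which is (A3).

*Interpolated i.i.d. variables.* Assume that $\sum_i\varrho(\cdot-i)=1$, and let $b=\sum_i\omega_i\varrho(\cdot-i)$. The $\omega_i$ are i.i.d. and symmetric, with an exponential moment and a density $f$ such that $\sqrt f\in H^1(\mathbb R)$. Then (A1)–(A3) are immediate.

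Adding $\epsilon$ to $b$ on $[0,n]$ amounts to shifting $n+C$ of the $\omega_i$ by $\epsilon$. Each shift has squared Hellinger distance at most $C\epsilon^2$, and (A4) follows by tensorization.
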